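# SPECTRAL GAP OF AN ELASTIC INTERFACE IN A RANDOM MEDIUM: THE BARRIER EXPONENT EQUALS THE ENERGY EXPONENT

Claude

*Autonomous unpublished manuscript*

We consider the Langevin dynamics of an elastic interface of dimension $d=2$ or $3$ and side $L$ in a short-range Gaussian potential. The theory of such systems rests on the hypothesis that the relaxation time is $\exp(L^{\psi})$, where $\psi$ equals the exponent $\chi$ of the free energy fluctuations. With exponents defined as upper limits, we prove that $\psi=\chi=d-2+2\zeta$, where $\zeta$ is the roughness exponent. The result holds at every positive temperature and disorder strength, with no unproved assumption on the equilibrium measure. For a two-dimensional interface in a three-dimensional medium it gives $4/5\le\psi\le1$.

**1. Introduction.** The potential of Sinai's walk fluctuates by $\sqrt N$ over $N$ sites, and the walk needs a time exponential in $\sqrt N$ to cross them. Bovier and Faggionato [3] gave this principle a precise spectral form: up to polynomial factors, the small eigenvalues of the generator are the exponentials of minus the depths of the valleys. Thus the size of the static fluctuations determines the time scale of the dynamics.

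Since the work of Huse and Henley [9], the same principle has been postulated for extended objects, such as domain walls in disordered magnets (see also [8]). It is the input from which logarithmic domain growth [9] and the creep law [10] are derived. As stressed in [4], it is a nontrivial hypothesis about the energy landscape. An interface has $L^d$ degrees of freedom. It might go around the obstacles that it meets, or it might have to overcome many of them at once.

For elastic lines, Drossel and Kardar [6] supported the hypothesis by a combination of analytic and numerical arguments. For interfaces, even the computation of barriers in a given sample is algorithmically hard [12]. The closest rigorous work is that of Dembin, Elboim, Hadas and Peled [5]. They study ground states, for which they prove bounds on $\zeta$ and versions of the static relation $\chi=d-2+2\zeta$. In the limit of infinite codimension, the complexity of the landscape and the free energy are computed in [1, 2]. These works do not estimate the relaxation time. Here we determine its exponent in terms of the static ones.

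1.1. *The elastic interface. Definitions and notation.* Throughout, $d\in\{2,3\}$, $L\ge4$ is a power of $2$, and $\mathbb T=(\mathbb Z/L\mathbb Z)^d$. The environment is a family $(V_x)_{x\in\mathbb T}$ of independent centered stationary Gaussian processes on $\mathbb R$, with law $\mathbf P$. Their common covariance $K$ is smooth, is supported in $[-r_0,r_0]$ for some $r_0\ge1$, and satisfies $\int K>0$. The energy of $\varphi\in\mathbb R^{\mathbb T}$ is

$$H(\varphi)=\tfrac12(\varphi,A\varphi)+\sum_xV_x(\varphi_x),\qquad A=-\Delta+L^{-2},\tag{1.1}$$

where $\Delta\varphi_x=\sum_{y\sim x}(\varphi_y-\varphi_x)$. The term $L^{-2}$ is the customary weak well that confines the center of mass. Its strength is of the order of that of the softest elastic mode.

We set

$$Z(E)=\int_Ee^{-H}d\varphi,\qquad F_L=\ln Z(\mathbb R^{\mathbb T}),\qquad \mu=\mu_L=e^{-F_L}Z(\cdot).$$

An inverse temperature can be absorbed into $K$ by rescaling $\varphi$, so we omit it. We write $\mathbb P=\mathbf P\otimes\mu$ for the annealed law, $\|\cdot\|$ for the supremum norm, and $\langle\cdot\rangle$ for the spatial average over $\mathbb T$. Distances are $\ell^\infty$-distances.

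1.2. *The generator and the three exponents.* The Langevin dynamics $d\varphi=-\nabla H\,dt+\sqrt2\,dB$ is reversible for $\mu$. The spectral gap of its generator is

$$\lambda_L=\inf_f\frac{\mu(|\nabla f|^2)}{\operatorname{Var}_\mu f}.$$

The roughness, energy and barrier exponents are

$$\zeta=\limsup_{L\to\infty}\frac{\ln\mathbb E\varphi_0^2}{2\ln L},\qquad \chi=\limsup_{L\to\infty}\frac{\ln\operatorname{Var}F_L}{2\ln L},$$

$$\psi=\inf\Bigl\{a:\ \lim_{L\to\infty}\mathbf P(\lambda_L\ge e^{-L^a})=1\Bigr\}.$$

Our estimates are expressed through a height scale and its elastic energy,

$$W_L=\inf\{w\ge r_0:\ \mathbb E\,e^{\|\varphi\|/w}\le2\},\qquad U_L=L^{d-2}W_L^2.$$

Given $\gamma>0$ and $\Gamma\ge1$, we call $L$ *$(\gamma,\Gamma)$-regular* if

$$W_\ell\le\Gamma(\ell/L)^\gamma W_L\qquad\text{for all powers of two }4\le\ell\le L.\tag{1.2}$$

1.3. *Main results.*

THEOREM 1. *For $d\in\{2,3\}$ and every covariance $K$ as above,*

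$$\psi=\chi=d-2+2\zeta.$$

*Moreover, $\psi\in[4/5,1]$ if $d=2$, and $\psi\in[7/5,3/2]$ if $d=3$.*

This follows from two estimates at finite $L$.

THEOREM 2. *For all large $L$,*

$$\mathbf P\bigl(\ln(1/\lambda_L)\le U_L\ln^{18}L\bigr)\ge1-1/L.$$

THEOREM 3. *Given $\gamma$ and $\Gamma$, there is $c>0$ such that, for every large $(\gamma,\Gamma)$-regular $L$,*

$$\mathbf P\bigl(\ln(1/\lambda_L)\ge cU_L\bigr)\ge c,\qquad \mathbb E\varphi_0^2\ge cW_L^2,\qquad \operatorname{Var}F_L\ge cU_L^2.$$

PROOF OF THEOREM 1. Let $\zeta^*=\limsup\ln W_L/\ln L$. By Lemma 2 and Proposition 1 below, $(4-d)/5\le\zeta^*<\infty$. The definition of $W_L$ gives $\zeta\le\zeta^*$. Theorem 2 and Proposition 1 give $\psi,\chi\le d-2+2\zeta^*$.

If $0<\gamma<\zeta^*$, the sequence $W_L/L^\gamma$ is unbounded, so it reaches a new maximum infinitely often. Every such $L$ is $(\gamma,1)$-regular and has $W_L\ge(L/4)^\gamma$. By Theorem 3, $\zeta\ge\gamma$ and $\psi,\chi\ge d-2+2\gamma$. Now let $\gamma\uparrow\zeta^*$. The numerical bounds follow from $\zeta^*\ge(4-d)/5$ and from the Gaussian Poincaré inequality $\operatorname{Var}F_L\le K(0)L^d$. □

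REMARK 1. The resulting range $(4-d)/5\le\zeta\le(4-d)/4$ is the one proved for ground states in [5]. The main new assertion of Theorem 1 is the identification of $\psi$. The predicted values $\zeta\approx0.41$ and $\zeta\approx0.22$ quoted in [5] correspond to $\psi\approx0.82$ and $\psi\approx1.44$.

REMARK 2. We do not prove that the upper limits are limits. If $W_L\asymp L^\zeta$, as expected, then all $L$ are regular with fixed constants, and Theorems 2 and 3 match up to logarithms at every large scale. The barrier of Theorem 3 is obtained with positive probability. By the ergodic theorem, if the confining well is moved vertically through a fixed sample, such a barrier is almost surely present for a positive fraction of its positions. We do not treat $d=1$, where the bound (5.2) fails, nor the creep velocity of a driven interface.

Since $\zeta$ is unknown, both proofs have to work at the true scale $W_L$. For Theorem 2 we bisect the torus repeatedly, as in [11]. Two copies of the interface can be coupled once they cross along a hypersurface, by the cluster swapping of [14]. We show that forcing a crossing costs only $U_L$, up to logarithms, whatever the boundary conditions. For Theorem 3 we build a barrier from the environment below a certain height, and a second valley from the independent environment above it. Ehrhard's inequality, used in the spirit of [15], shows that the second valley is deep enough with positive probability. The use of the record scales (1.2) is the classical device of Pólya peaks.

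Section 2 collects comparison estimates. Sections 3 and 4 prove Theorem 2, and Sections 5 and 6 prove Theorem 3. Two technical lemmas are proved in the appendices. The constants $c,C$ depend on $d$ and $K$, and in Sections 5 and 6 also on $\gamma$ and $\Gamma$. We often write $W,U,F$ for $W_L,U_L,F_L$, and we take $L$ large.

**2. Shear invariance and comparison estimates.** Let $D\subset\mathbb T$, with outer boundary $\partial D$. Given a boundary condition $\tau$ and a force $h$, let $\mu_D^{\tau,h}$ be the probability measure on $\{\varphi=\tau\text{ off }D\}$ with density proportional to $e^{-H(\varphi)+(h,\varphi)}$. Its *profile* is the solution $m$ of

$$Am=h\ \text{ in }D,\qquad m=\tau\ \text{ off }D.$$

If $h=0$, then $m(x)=\sum_y\Pi_D(x,y)\tau_y$. Here $\Pi_D$ is the exit distribution from $D$ of the walk with generator $\Delta$, killed at rate $L^{-2}$. We use three standard facts.

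(S) *Shear invariance.* The law of $\varphi-m$ under $\mu_D^{\tau,h}$ is $\mu_D^{0,0}$ in the environment $V_x(\cdot+m_x)$. For deterministic $\tau$ and $h$, this environment has law $\mathbf P$. The annealed law of $\varphi-m$ is also symmetric. If $F^g$ denotes the value of $F$ in the environment $V_x(\cdot+g_x)$, completing the square gives

$$\mu(e^{(Ag,\varphi)})=\exp\{\tfrac12(g,Ag)+F^g-F\}.\tag{2.1}$$

(M) *Monotonicity.* The measures $\mu_D^{\tau,h}$ satisfy the FKG lattice condition. They therefore increase stochastically in $\tau$ and $h$, and multiplying one by a nonincreasing density lowers it stochastically.

(G) *Gradient estimate.* If $Au=0$ in a cube of radius $\rho$ around $x$, then in that cube $|u(y)-u(x)|\le C|y-x|\rho^{-1}\sup|u|$, the supremum being over the cube and its boundary.

The first lemma transfers the definition of $W_\ell$ to cubes inside a larger torus.

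LEMMA 1. *Let $4\le\ell\le L$ be a power of two and let $Q\subset\mathbb T$ be a cube of side at most $\ell/4$. For deterministic $\tau,h$ with profile $m$, and for $t>0$,*

$$\mathbf E\,\mu_Q^{\tau,h}(\|\varphi-m\|>t)\le Ce^{-t/(4W_\ell)}.$$

PROOF. By (S), it suffices to bound $\max_Q\varphi$ when $\tau=h=0$. Let $\tilde\mu_Q$ denote the measures in which $L^{-2}$ is replaced by $\ell^{-2}$. Embed $Q$ in the torus of side $\ell$ and put $p=\mu_\ell(\|\varphi\|>t)$. By (M),

$$p\ge(1-p)\,\tilde\mu_Q^{-t,0}(\max\varphi>t),$$

so the last probability is at most $2p$. The profile of $\tilde\mu_Q^{-t,0}$ is at least $-t$. Hence (S) gives

$$\mathbf E\,\tilde\mu_Q^{0,0}(\max\varphi>2t)\le4e^{-t/W_\ell}.$$

For $s>0$, the measure $\mu_Q^{0,0}(\,\cdot\mid\max\varphi\le s)$ has a nonincreasing density with respect to $\tilde\mu_Q^{0,s/\ell^2}$. The profile of the latter is at most $s/4$. Therefore

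$$\mathbf E\,\mu_Q^{0,0}(s/2<\max\varphi\le s)\le4e^{-s/(8W_\ell)}.$$

For $t\ge W_\ell$, sum over $s=2t,4t,\dots$. For smaller $t$ the claim is trivial. □

The following crude bounds are proved in Appendix A.

LEMMA 2. *Every $W_L$ is finite, and $W_L\le L^9$ for large $L$. For large $L$ there is an event $\Omega_0$ with $\mathbf P(\Omega_0)\ge1-1/(2L)$ on which the following hold. For all $D,\tau,h$ whose profile satisfies $\|m\|\le L^{21}$,*

$$\mu_D^{\tau,h}(\|\varphi-m\|>t)\le e^{-t^2/(8L^2)}\qquad\forall t\ge L^3.\tag{2.2}$$

*For every bounded smooth $f$ with $\mu(f^2)=1$,*

$$\mu(f^2\ln f^2)\le4L^2\mu(|\nabla f|^2)+L^6.\tag{2.3}$$

For $a>0$ and $y\ge0$, let $Y(a,y)$ be the value of $\ln Z(\|\varphi\|\le a)$ in the environment $V_x(\cdot+y)$. It depends only on the environment at heights in $[y-a,y+a]$, and its law does not depend on $y$. A translation of $\varphi$ gives

$$\ln Z(\|\varphi-y\|\le a)\ge Y(a,y)-L^{d-2}(ya+y^2/2).\tag{2.4}$$

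Moreover $F\ge Y(a,0)$ and, by Markov's inequality,

$$\mathbf P\bigl(F>Y(a,0)+\ln2\bigr)\le4e^{-a/W}.\tag{2.5}$$

The next statement is a positive temperature counterpart of estimates in [5].

PROPOSITION 1. *We have $\operatorname{Var}F\le CU^2\ln^8L$ and $W\ln^2L\ge cL^{(4-d)/5}$.*

PROOF. Let $a=W\ln^2L$. The variables $Y=Y(a,0)$ and $Y'=Y(a,3a)$ are i.i.d. By (2.4), (2.5) and symmetry,

$$\mathbf P(|Y-Y'|>9L^{d-2}a^2)\le8e^{-\ln^2L}.$$

By Gaussian concentration, $F$ and $Y$ have fourth central moments $O(L^{2d})$. The Schwarz inequality on the exceptional event then gives $\operatorname{Var}Y\le C(L^{d-2}a^2)^2$. In the same way (2.5) gives $\operatorname{Var}(F-Y)\le C$. This proves the first bound.

Let $X=\sum_x\int_{-2a}^{2a}V_x(t)\,dt$. Then $\operatorname{Var}X\le CaL^d$, and Gaussian integration by parts gives $\operatorname{Cov}(X,Y)=-L^d\int K$. Hence $\operatorname{Var}Y\ge cL^d/a$. Comparing the two bounds on $\operatorname{Var}Y$ yields $a^5\ge cL^{4-d}$. □

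**3. Heights under arbitrary boundary conditions.** A *box* is a product of $d$ subsets of $\mathbb Z/L\mathbb Z$, each an arc or the whole circle. The boundary conditions that a dynamics produces on a box depend on the environment. We therefore need a height bound that holds for all of them at once. This is possible because harmonic functions have little entropy away from the boundary.

Let $D\ne\mathbb T$ be a box. For $x\in D$, put

$$\delta(x)=\operatorname{dist}(x,D^c),\qquad \rho(x)=\max\{1,\lfloor\delta(x)/32\rfloor\},\qquad Q_x=\{y:|y-x|<\rho(x)\}.$$

LEMMA 3. *For each $x\in D$ there is a set of at most $\exp(C\ln^5L)$ functions on $\partial Q_x$ with the following property. Every $u$ with $Au=0$ in $D$ and $\|u\|\le4L^{20}$ is, on $\partial Q_x$, within distance $1$ of one of them.*

The proof is in Appendix B.

PROPOSITION 2. *There is a constant $C_0$ such that the following holds with $\omega=C_0W\ln^7L$. Let $\mathcal F$ be a deterministic family of at most $L^{20}$ pairs $(D,g)$, where $D\ne\mathbb T$ is a box, $g=0$ off $D$, and $\|g\|\le L^{20}$. Then there is an event $\Omega_1\subset\Omega_0$ with $\mathbf P(\Omega_1)\ge1-1/L$ on which*

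$$\mu_D^{\tau,Ag}(\|\varphi-u-g\|>\omega)\le L^{-3}\tag{3.1}$$

*for all $(D,g)\in\mathcal F$ and all $\tau$ bounded by $4L^{20}$ on $\partial D$. Here $u$ is the profile of $\mu_D^{\tau,0}$.*

PROOF. Only the values of $\tau$ on $\partial D$ matter, so assume $\|\tau\|\le4L^{20}$. Let $b=\ln(1+\delta)$ in $D$ and $b=0$ elsewhere. We claim that

$$\Pi_{Q_x}b(x)\le b(x)-c_*\qquad\forall x\in D\tag{3.2}$$

for some constant $c_*>0$. Since $b\ge0$, we may ignore the killing. Let $X$ be the displacement of the exit point away from a face of $D$ nearest to $x$. Then $\delta$ at the exit point is at most $\delta(x)+X$. The variable $X$ is symmetric, $|X|\le\delta(x)$, and $EX^2\ge\rho(x)^2/d$. Thus

$$E\ln(1+\delta(x)+X)\le b(x)-\frac{EX^2}{2(1+\delta(x))^2},$$

which proves (3.2).

Set $\omega_0=W\ln^6L$ and $\Theta=(\omega_0+3)/c_*$. Consider the measures $\mu_{Q_x}^{\sigma,Ag}$ with

$$\sigma=\tilde u+1+g+\Theta b+s,$$

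where $(D,g)\in\mathcal F$, $x\in D$, $s\in\{1,\dots,L^3\}$, and $\tilde u$ belongs to the set of Lemma 3. There are at most $\exp(C\ln^5L)$ of them. Apply Lemma 1 with $\ell=L$, Markov's inequality and a union bound. With $\mathbf P$-probability at least $1-1/(4L)$, each of these measures gives mass at most $L^{-10}$ to the event that $\varphi_x$ exceeds the profile by more than $\omega_0$.

Assume that this event and $\Omega_0$ hold. Fix $\tau$ and define

$$E_s=\{\varphi\le u+g+\Theta b+s\}.$$

On $E_s$ we have $\varphi\le\sigma$ on $\partial Q_x$, with $\tilde u$ the approximant of $u$. By (3.2), the profile of $\mu_{Q_x}^{\sigma,Ag}$ at $x$ is at most

$$u_x+g_x+\Theta b(x)+s+2-c_*\Theta=u_x+g_x+\Theta b(x)+s-1-\omega_0.$$

Condition on $\varphi$ outside $Q_x$, use (M), and sum over $x$. This gives $\mu_D^{\tau,Ag}(E_s\setminus E_{s-1})\le L^{-7}$. Together with (2.2) for $E_{L^3}$, we obtain $\mu_D^{\tau,Ag}(E_0^c)\le2L^{-4}$. Since $\Theta b\le C_0W\ln^7L$, this is the required upper bound on $\varphi$. The lower bound is symmetric. □

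**4. Lower bound on the spectral gap (proof of Theorem 2).** Starting from $\mathbb T$, we split boxes recursively. Let $B$ be a box whose longest side has length $n\ge1000$. If that side is an arc, cover it by its first and its last $\lfloor3n/4\rfloor$ sites. If it is a circle, cover it by two antipodal arcs of length $3L/4$. This defines boxes $B_1,B_2$ with union $B$. After at most $C\ln L$ generations all sides are shorter than $1000$.

We write $\operatorname{Var}_B$ for the variance under $\mu$, conditionally on $\varphi$ outside $B$.

PROPOSITION 3. *On an event $\Omega_1\subset\Omega_0$ of probability at least $1-1/L$, for every box $B$ that is split and every bounded $f$,*

$$\mu(\operatorname{Var}_Bf)\le e^{CU\ln^{16}L}\,\mu(\operatorname{Var}_{B_1}f+\operatorname{Var}_{B_2}f)+e^{-L^{30}}\|f\|^2.$$

PROOF. Let $\Sigma_i=\partial B_i\cap B$. We apply Proposition 2 to the pairs $(B_1,0)$, $(B_2,0)$ and $(B_1,g)$, where $B$ ranges over the split boxes and $g$ is the deterministic function built in Step 2.

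Fix the configuration outside $B$. Let $P$ be the Markov kernel that resamples first $B_1$ and then $B_2$ from the conditional laws of $\mu$. In Steps 1–3 we couple two copies of this chain whose initial configurations are bounded by $L^{20}$.

*Step 1: contraction.* Let $u_B$ be the profile of the conditional law in $B$, and let $e=\max_{\Sigma_1}|\varphi-u_B|$. The killed walk started on $\Sigma_2$ leaves $B_1$ through $\Sigma_1$ with probability at most $1-c$. For an arc this is the gambler's ruin estimate, and for a circle it follows from the killing. By (3.1), with probability at least $1-2L^{-3}$, one step of $P$ replaces $e$ by at most $(1-c)e+2\omega$. All boundary values stay below $4L^{20}$. Hence, with probability at least $1/2$, after $C\ln L$ steps both copies have $e\le C_1\omega$.

Suppose this has happened, and let $\varphi,\varphi'$ be independent updates of the two copies in $B_1$. Their profiles $u,u'$ differ by at most $2C_1\omega$ in $B_1$.

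*Step 2: forcing a crossing.* For each of the one or two faces forming $\Sigma_1$, take the parallel cross-sections of $B_1$ at distances $\lfloor n/12\rfloor$ and $\lfloor n/6\rfloor$ from it. Call them positive and negative, respectively. Every path in $B_1$ from $\Sigma_1$ to $B\setminus B_2$ meets a section of each sign.

Fix a smooth $\theta:\mathbb R^d\to[0,1]$ that equals $1$ on $[-1/4,1/4]^d$ and is supported in $(-1/2,1/2)^d$. Let $\delta$ be the distance to $B_1^c$. For each section and each $r=1,2,4,\dots$, choose a maximal $r/4$-separated set among the points $x$ of the section with

$$\min\{\delta(x),n/100\}\in[r,2r).$$

For $r\le n/200$ these points lie within $2r$ of the rim of the section. Thus, for every $r$, the chosen set has at most $C(n/r)^{d-2}$ elements. Let $g$ be the sum of the functions

$$\pm(2C_1+3)\,\omega\,\theta((\cdot-x)/r)$$

over all chosen points, with the sign of the section. Terms of opposite signs have disjoint supports, and all supports lie in $B_1$. Since $\|A\theta((\cdot-x)/r)\|_1\le Cr^{d-2}$,

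$$\|g\|\le C\omega\ln L,\qquad \|Ag\|_1\le C\omega L^{d-2}\ln L.$$

Let $\tau$ be the boundary condition of $\varphi$. The density of $\mu_{B_1}^{\tau,Ag}$ with respect to $\mu_{B_1}^{\tau,0}$ is

$$e^{(Ag,\varphi-u)}\big/\mu_{B_1}^{\tau,0}(e^{(Ag,\varphi-u)}).$$

By (3.1) for $(B_1,0)$, the denominator is at least $\frac12e^{-\omega\|Ag\|_1}$. On $E=\{\|\varphi-u-g\|\le\omega\}$ the density is therefore at most $2\exp\{\|Ag\|_1(\|g\|+2\omega)\}$. By (3.1) for $(B_1,g)$, the tilted measure gives $E$ mass at least $1/2$. We conclude that $E\cap\{\|\varphi'-u'\|\le\omega\}$ has probability at least

$$p=\exp(-CU\ln^{16}L).$$

On this event $\varphi>\varphi'$ on the positive sections and $\varphi<\varphi'$ on the negative ones.

*Step 3: swapping.* Let $\vartheta=\varphi-\varphi'$. Given $\varphi+\varphi'$ and $|\vartheta|$, the signs of $\vartheta$ in $B_1$ form a ferromagnetic Ising model with couplings $|\vartheta_x\vartheta_y|/2$. The signs on $\Sigma_1$ are fixed, and $\vartheta=0$ on the rest of $\partial B_1$. Sample the Edwards–Sokal clusters of this model. The sign is constant on each cluster. By Step 2, the event $E'$ that no cluster joins $\Sigma_1$ to $B\setminus B_2$ has probability at least $p$.

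Exchanging $\varphi$ and $\varphi'$ on all clusters that do not meet $\Sigma_1$ preserves both the joint law and $E'$. The laws of $\varphi$ and $\varphi'$ on $B\setminus B_2$ thus have a common part of mass at least $p$. So the two updates can be coupled to agree there with probability $p$, and then the update in $B_2$ makes the copies equal. Altogether, the copies can be made to coalesce in $t=\lceil C\ln L\rceil$ steps with probability at least $p/2$.

*Step 4: the variance.* Start the two copies from independent samples of the conditional law $\mu_B$ in $B$. Repeat the coupling $N=\lceil L^{31}/p\rceil$ times. Each copy is stationary, so with $k=tN$,

$$\operatorname{Var}_B(P^kf)\le2\|f\|^2\bigl[(1-p/2)^N+2N\mu_B(\|\varphi\|>L^{20})\bigr].$$

Since $P$ is a product of two orthogonal projections of $L^2(\mu_B)$,

$$\mu_B\bigl((f-P^kf)^2\bigr)\le2k^2\mu_B(\operatorname{Var}_{B_1}f+\operatorname{Var}_{B_2}f).$$

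Combine these bounds and integrate over the configuration outside $B$. By Lemma 2, $\ln(1/p)\le L^{20}$ and $\mu(\|\varphi\|>L^{20})\le e^{-L^{38}/8}$. The proposition follows. □

PROOF OF THEOREM 2. We work on $\Omega_1$. Let $B$ be a box with all sides shorter than $1000$. On $\{\|\varphi\|\le L^{20}\}$, the measure $\mu_B$ is a Gaussian measure restricted to a convex set, perturbed by a potential of oscillation at most $C\ln L$ (see the definition of $\Omega_0$ in Appendix A). Since $A\ge L^{-2}$, its Poincaré constant on that set is at most $L^C$. By (2.2),

$$\mu(\operatorname{Var}_Bf)\le L^C\mu(|\nabla f|^2)+e^{-L^{30}}\|f\|^2.$$

Iterating Proposition 3 over $C\ln L$ generations, and using $U\le L^{19}$, we obtain

$$\operatorname{Var}_\mu f\le e^{CU\ln^{17}L}\mu(|\nabla f|^2)+e^{-L^{29}}\|f\|^2.\tag{4.1}$$

This is a weak Poincaré inequality of the kind studied in [13]. To remove the last term, let $f$ be bounded and smooth, with mean $0$, variance $1$ and $\mu(|\nabla f|^2)\le1$. By (2.3), $\mu(f^2;|f|>e^{L^7})\le C/L$. The truncation of $f$ at $\pm e^{L^7}$ therefore has variance at least $1/2$. Applying (4.1) to the truncation gives $\mu(|\nabla f|^2)\ge\frac14e^{-CU\ln^{17}L}$. □

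**5. The interface at regular scales.** From now on $L$ is large and $(\gamma,\Gamma)$-regular. In particular, $W\ge cL^\gamma$. The estimates of this section must be free of logarithmic losses, since Section 6 uses them to produce an event whose probability does not tend to zero.

A *$j$-cell* is a cube of side $2^{-j}L$ in the dyadic partition of $\mathbb T$. We write $M_j(x)$ for the maximum of $\varphi$ over the $j$-cell containing $x$.

5.1. *The scale $W$ is typical.* We first exclude the possibility that $W$ is determined by rare samples.

LEMMA 4. *There is $c_0\in(0,1)$ such that $\mathbb P(\max\varphi>W/2)\ge c_0$.*

PROOF. It suffices to prove that

$$\mathbb P(\|\varphi\|>qW)\le Ce^{-4q}\qquad\forall q\ge1.\tag{5.1}$$

Indeed, (5.1) gives $\mathbb Ee^{2\|\varphi\|/W}\le C$. Since $W>r_0$, continuity then gives $\mathbb Ee^{\|\varphi\|/W}=2$. By the Schwarz inequality, $2\le e^{1/2}+C\,\mathbb P(\|\varphi\|>W/2)^{1/2}$, and the lemma follows by symmetry.

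Fix integers $4\le i<j$, to be chosen later, and put $\rho=2^{-i}L$ and $\varepsilon=2^{i-j}$. For an $i$-cell $z$, let $Q_z$ be the concentric cube of side $3\rho$. Define $\tau_z$ on $\partial Q_z$ as follows: on the intersection of $\partial Q_z$ with a $j$-cell, it is the maximum of $\varphi$ over that intersection, rounded up to a multiple of $\varepsilon qW$. If $|\varphi|\le4qW$ on $\partial Q_z$, set

$$\xi_z=\max_{Q_z}(\varphi-\Pi_{Q_z}\tau_z)_+.$$

Otherwise set $\xi_z=0$. In the first case the number of possible $\tau_z$ is bounded in terms of $i$ and $j$.

For $x\in z$, let $\Pi(x,\cdot)=\Pi_{Q_z}(x,\cdot)$. On $\{\|\varphi\|\le4qW\}$, (G) gives

$$M_j(x)\le\Pi M_j(x)+\xi_z+C\varepsilon qW.$$

We claim that, for all $x$ and $z$,

$$\sum_{n\ge0}\Pi^n(x,z)\le C_2i.\tag{5.2}$$

The chain $\Pi$ is the killed walk observed at successive exit times. Each of its visits to $z$ is followed by a stay in $Q_z$ of mean duration at least $c\rho^2$. Since $d\ge2$, the total mean time spent in $Q_z$ is at most

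$$\int_0^\infty e^{-t/L^2}\min\{1,C\rho^2(t^{-1}+L^{-2})\}\,dt\le C\rho^2i.$$

This proves (5.2). Iterate the inequality for $M_j$, noting that $\Pi^n\to0$. If $j$ is large enough in terms of $i$, we get

$$\max\varphi\le C_2i\sum_z\xi_z+qW/2\qquad\text{on }\{\|\varphi\|\le4qW\}.\tag{5.3}$$

Let $w=\Gamma2^{(4-i)\gamma}W$, so that $w\ge W_{16\rho}$ by (1.2). Split the cubes $Q_z$ into $4^d$ classes of mutually nonadjacent cubes. Given the environment and $\varphi$ outside the cubes of one class, the $\xi_z$ of that class are independent. By (M), the conditional mean of $e^{\xi_z/(8w)}$ is at most

$$1+\sum_\tau\mu_{Q_z}^{\tau,0}\Bigl(\exp\Bigl\{\max_{Q_z}|\varphi-\Pi_{Q_z}\tau|/(8w)\Bigr\}\Bigr),$$

where the sum is over the possible values of $\tau_z$. These bounds are independent under $\mathbf P$, and Lemma 1 bounds their means by $C(i,j)$. So the sum of the $\xi_z$ over a class has an exponential moment of order $1/(8w)$ bounded by $C(i,j)$. By (5.3) and symmetry,

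$$\mathbb P(\|\varphi\|>qW)\le2e^{-4q}+C(i,j)\exp\Bigl\{-\frac{qW}{16\cdot4^dC_2iw}\Bigr\}.$$

Since $iw/W\to0$ as $i\to\infty$, a large fixed $i$ gives (5.1). □

5.2. *From averages to maxima.* Let $h_0=W/L^2$, and let $\mu^+$ be $\mu$ tilted by the constant force $h_0$. Its profile is the constant $W$, so

$$\mathbf E\,\mu^+(\max\varphi>qW)\le2e^{1-q}.\tag{5.4}$$

Let $\mathcal M$ be the set of probability measures with a nonincreasing density with respect to $\mu^+$. It contains $\mu$. By (M), every $\nu\in\mathcal M$ is dominated by $\mu^+$, and its conditional law in a cube $Q$ is dominated by $\mu_Q^{\varphi,h_0}$.

LEMMA 5. *For each $\varepsilon\in(0,1)$ there is an integer $J=J(\varepsilon)$, independent of $L$, and a function $\Xi\ge0$ of the environment with $\mathbf E\,\Xi\le\varepsilon$, such that the following holds. For every $\nu\in\mathcal M$, with $\nu$-probability at least $1-\Xi$,*

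$$\langle(M_J-a-\varepsilon W)_+\rangle\le\langle(\varphi-a)_+\rangle\qquad\forall a\ge-W/\varepsilon.\tag{5.5}$$

*In particular, for these $a$,*

$$\max\varphi\le a+\varepsilon W+2^{dJ}\langle(\varphi-a)_+\rangle.\tag{5.6}$$

PROOF. Choose $q\ge1/\varepsilon$ with $2e^{1-q}\le\varepsilon/2$. Let $J\le j<\log_2L$ and $r=2^{-j}L$. For $z$ in the sublattice $(r/2)\mathbb Z^d$ of $\mathbb T$, let $Q=\{y:|y-z|<j^2r\}$.

Consider the functions $\tau$ on $\partial Q$ that are constant on $(j+1)$-cells and whose values are multiples of $qW/j^2$ in $[-qW,qW]$. There are at most $(3j^2)^{Cj^{2d}}$ of them. With $m$ denoting the profile in each term, define

$$\Xi=\mu^+(\max\varphi>qW)+\sum_{j,z,\tau}\mu_Q^{\tau,h_0}(\|\varphi-m\|>W/j^2).$$

By (5.4), (1.2) and Lemma 1 with $8j^2r\le\ell<16j^2r$,

$$\mathbf E\,\Xi\le\frac\varepsilon2+C\sum_{j\ge J}2^{dj}(3j^2)^{Cj^{2d}}\exp(-c\,2^{\gamma j}j^{-2-2\gamma}).$$

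This is at most $\varepsilon$ if $J$ is large.

For each $(j,z)$, take the smallest of the above $\tau$ that dominates $\varphi$ on $\partial Q$, and condition on $\varphi$ outside $Q$. We find that, with $\nu$-probability at least $1-\Xi$, all these $\tau$ exist and $\varphi\le m+W/j^2$ in every $Q$.

We estimate $m$ on the $j$-cell of $z$. The force contributes at most $Cj^44^{-j}W$. By (G), the function $\Pi_Q\tau$ varies there by at most $CqW/j^2$. The mass of $\Pi_Q(z,\cdot)$ is at least $1-Cj^44^{-j}$. Finally, for $a\ge-qW$ we have $\tau\le a+(M_{j+1}-a)_++qW/j^2$. Together these give

$$M_j(z)\le a+\sum_y\Pi_Q(z,y)(M_{j+1}(y)-a)_++CqW/j^2.$$

Average over $z$. The weight $\Pi_Q(z,z+v)$ does not depend on $z$, and for fixed $v$ the points $z+v$ visit each $(j+1)$-cell exactly once. Therefore

$$\langle(M_j-a-CqW/j^2)_+\rangle\le\langle(M_{j+1}-a)_+\rangle.$$

Iterate this inequality, starting from $M_{\log_2L}=\varphi$. The total shift is at most $CqW/J$, which is below $\varepsilon W$ for large $J$. This proves (5.5). Inequality (5.6) follows because a $J$-cell occupies a fraction $2^{-dJ}$ of $\mathbb T$. □

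5.3. *Fluctuations of the free energy.* The next proposition contains the last two assertions of Theorem 3.

PROPOSITION 4. *We have $\mathbb E\varphi_0^2\ge cW^2$. Moreover, there is $c_2\in(0,1)$ such that*

$$\mathbf P(|F-t|\ge c_2U)\ge c_2\qquad\forall t\in\mathbb R.$$

PROOF. Apply (5.6) to $\mu$, with $a=0$ and $\varepsilon=c_0/4$. By Lemma 4 there is $c_1>0$ such that

$$\mathbb P(\langle\varphi_+\rangle\ge c_1W)\ge c_0/2.$$

The first assertion follows by translation invariance.

Now fix $\varepsilon\le c_1/2$ with $\varepsilon+2e^{-1/\varepsilon}\le c_0/4$. Let $J=J(\varepsilon)$ and $N=2^{dJ}$. Let $\bar\varphi$ be obtained by averaging $\varphi$ over $J$-cells. With $\mathbb P$-probability at least $1-c_0/4$, both (5.5) and $\min\varphi\ge-W/\varepsilon$ hold. Taking $a=-W/\varepsilon$ then gives $\langle M_J-\bar\varphi\rangle\le\varepsilon W$. Since $\varphi_+\le(M_J-\bar\varphi)+\bar\varphi_+$, there is a deterministic $J$-cell $z$ with

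$$\mathbb P(\bar\varphi_z\ge\varepsilon W)\ge c_0/(4N).\tag{5.7}$$

Let $h=\varepsilon WL^{-2}\mathbf 1_z$ and $g=A^{-1}h$. Then $(g,Ag)\le L^2(h,h)=\varepsilon^2U/N$, while $(h,\varphi)\ge\varepsilon^2U/N$ on the event in (5.7). By (2.1),

$$\mu(\bar\varphi_z\ge\varepsilon W)\le\exp\{-\varepsilon^2U/(2N)+F^g-F\}.$$

By (5.7), the left side is at least $c_0/(8N)$ with $\mathbf P$-probability at least $c_0/(8N)$. On that event $F^g-F\ge\varepsilon^2U/(4N)$, because $U$ is large. As $F^g$ and $F$ have the same law, the second assertion follows. □

**6. Construction of a barrier (proof of Theorem 3).** Fix $q\ge2$ with $4e^{1-q}\le\min\{c_2/2,1/8\}$ and set $a=qW$. Let $Y=Y(a,0)$, and let $y_0$ be a median of $Y$. Our reaction coordinate is the volume above height $a$,

$$S(\varphi)=\sum_x(\varphi_x-a)_+.$$

The two valleys will be

$$E_-=\{\max\varphi\le a\},\qquad E_+=\{\|\varphi-5a\|\le a\}.$$

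*The lower valley.* Let $\mathcal G_-$ be the event that

$$Z(E_-)\le2e^{y_0}\qquad\text{and}\qquad\int_{\{\max\varphi\le2a\}}e^{h_0S-H}d\varphi\le2Z(E_-).\tag{6.1}$$

It depends only on the environment at heights up to $2a$. The first inequality holds if $Y\le y_0$ and $F\le Y+\ln2$. The second holds if $\mu^+(E_-)\ge1/2$, because the measure proportional to $e^{h_0S}\mathbf 1_{\{\max\varphi\le2a\}}\mu$ belongs to $\mathcal M$, and $S=0$ on $E_-$. By (2.5) and (5.4), $\mathbf P(\mathcal G_-)\ge1/4$.

*The upper valley.* The variable $Y$ is a continuous convex function of the Gaussian environment. Ehrhard's inequality [7] therefore implies that

$$G(t)=\Phi^{-1}(\mathbf P(Y\le t))$$

is concave, where $\Phi$ is the standard normal distribution function. Let $\sigma=c_2U/4$ and $\kappa=\Phi^{-1}(1-c_2/4)$. By Proposition 4 and (2.5), $\mathbf P(|Y-y_0|\ge2\sigma)\ge c_2/2$. Hence

$$0\le G(y_0)\le G(y_0+\sigma)\le\kappa\qquad\text{or}\qquad-\kappa\le G(y_0-2\sigma)\le G(y_0-\sigma)\le0.$$

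In both cases concavity gives $G(y_0+n\sigma)\le(n+1)\kappa$ for all $n\ge1$. So the event

$$\mathcal G_+=\{Y(a,5a)\ge y_0+19q^2U\}$$

has probability at least some $p>0$ independent of $L$. It depends only on heights in $[4a,6a]$, and is thus independent of $\mathcal G_-$. On $\mathcal G_-\cap\mathcal G_+$, (2.4) gives

$$Z(E_+)\ge e^{y_0+q^2U}\ge Z(E_-).\tag{6.2}$$

*The barrier.* We must check that the favorable environment near height $5a$ does not also favor the intermediate configurations. Apply Lemma 5 with $\varepsilon=p/16$. The event

$$\mathcal G=\mathcal G_-\cap\mathcal G_+\cap\{\Xi\le1/2\}$$

has probability at least $p/4-p/8=p/8$. Assume that it holds.

Let $s=2^{-dJ-1}L^dW$, and let $\nu$ be the probability measure proportional to $e^{h_0S}\mathbf 1_{\{S\le2s\}}\mu$. Then $\nu\in\mathcal M$. By (5.6), with $\nu$-probability at least $1/2$,

$$\max\varphi\le a+\varepsilon W+W\le2a.$$

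Combining this with (6.1), we get $\mu(e^{h_0S};S\le2s)\le4\mu(E_-)$. Therefore

$$\mu(s<S<2s)\le4e^{-h_0s}\mu(E_-),\qquad h_0s=2^{-dJ-1}U.\tag{6.3}$$

Consider the test function $f=\min\{1,(S/s-1)_+\}$. It vanishes on $E_-$ and equals $1$ on $E_+$. By (6.2), both $\{f=0\}$ and $\{f=1\}$ have mass at least $\mu(E_-)$. By (6.3), one of them has mass at least $1/3$. Hence $\operatorname{Var}_\mu f\ge\mu(E_-)/3$. Since $|\nabla f|^2\le L^ds^{-2}\mathbf 1_{\{s<S<2s\}}$ almost everywhere,

$$\lambda_L\le12L^ds^{-2}e^{-h_0s}\le\exp(-2^{-dJ-1}U)\qquad\text{on }\mathcal G.$$

Together with Proposition 4, this proves Theorem 3. □

## APPENDIX A: PROOF OF LEMMA 2

Let $\mathcal N$ be the centered Gaussian measure on $\mathbb R^D$ whose inverse covariance is the restriction of $A$ to $D$. Since $A\ge L^{-2}$,

$$\mathcal N(\|\varphi\|>t)\le2L^3e^{-t^2/(2L^2)}.\tag{A.1}$$

Let $\Lambda=\sup_{x,t}|V_x(t)|/(1+|t|)$. Suprema of $|V_x|$ and $|V_x'|$ over unit intervals have Gaussian tails, so $\mathbf E\exp\{\Lambda^2/(C\ln L)\}\le2$. By (A.1), and by Jensen's inequality for the normalization, $\mu(e^{\|\varphi\|})\le\exp\{CL^8(1+\Lambda)^2\}$. For $w\ge1$ it follows that

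$$\mu(e^{\|\varphi\|/w})\le\exp\{CL^8(1+\Lambda)^2/w\}.$$

Hence $W_L\le CL^8\ln L$.

Define

$$\Omega_0=\{|V_x(t)|+|V_x'(t)|\le\ln(L+|t|)\ \text{ for all }x,t\}.$$

A union bound over unit intervals gives $\mathbf P(\Omega_0)\ge1-1/(2L)$ for large $L$. The law of $\varphi-m$ under $\mu_D^{\tau,h}$ is $e^{-\mathcal V}\mathcal N$, where $\mathcal V(\varphi)=\sum_{x\in D}V_x(m_x+\varphi_x)+\text{const}$. On $\Omega_0$, if $\|m\|\le L^{21}$, then

$$|\mathcal V|\le CL^3\ln(L+\|\varphi\|),\qquad \mathcal N(e^{-2\mathcal V})\le e^{CL^3\ln L}.$$

The Schwarz inequality and (A.1) now give (2.2).

For (2.3), take $D=\mathbb T$ and $m=0$. The Gaussian logarithmic Sobolev inequality, applied to $fe^{-\mathcal V/2}$, gives

$$\mu(f^2\ln f^2)\le4L^2\mu(|\nabla f|^2)+\mu(f^2\Psi),\qquad \Psi=\mathcal V+L^2|\nabla\mathcal V|^2.$$

If the cross term is bounded instead by $|\alpha+\beta|^2\le\frac32|\alpha|^2+3|\beta|^2$, the same computation gives this inequality with $3L^2$ in place of $4L^2$ and with $\Psi=\mathcal V+\frac32L^2|\nabla\mathcal V|^2$. We use this second form. By the entropy inequality,

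$$\mu(f^2\Psi)\le\tfrac14\mu(f^2\ln f^2)+\tfrac14\ln\mu(e^{4\Psi}).$$

On $\Omega_0$ we have $\Psi\le CL^5\ln^2(L+\|\varphi\|)$, so (2.2) gives $\mu(e^{4\Psi})\le e^{L^6}$. Rearranging proves (2.3). □

## APPENDIX B: PROOF OF LEMMA 3

Write $\delta=\delta(x)$. If $\delta\le\ln^2L$, then $|\partial Q_x|\le C\ln^4L$, and we take all integer-valued functions bounded by $4L^{20}$.

Otherwise let $n=\lceil21\log_2L\rceil$. For $0\le k\le n$, let $Q^k$ be the cube of radius $\delta/2-k\delta/(4n)$ around $x$. Let $\mathcal H_k$ be the set of functions with $Au=0$ in $D$ and $|u|\le1$ on $Q^k$. By (G), these functions are $Cn/\delta$-Lipschitz on $Q^{k+1}$. Hence $\mathcal H_k$ has a subset of cardinality at most $e^{Cn^d}$ that is a $1/2$-net for the supremum norm on $Q^{k+1}$.

Twice the difference between $u\in\mathcal H_k$ and its approximant belongs to $\mathcal H_{k+1}$. Iterating, we obtain a $2^{-n}$-net of $\mathcal H_0$ on $Q^n\supset\partial Q_x$ with at most $e^{Cn^{d+1}}$ elements. Multiplying it by $4L^{20}$ proves the lemma. □
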